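\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}

\begin{document}

\title{Internal solitary waves without ripples in stratified fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady waves of the two-dimensional Euler equations for a stably stratified fluid, at speeds slightly above the second long-wave speed. Under a free surface these are the waves of the first internal mode, and under a rigid lid they are the mode-2 waves. They resonate with a shorter linear wave, and the solutions constructed so far for general stratifications carry ripples out to infinity. We prove that exact, exponentially localized solitary waves exist at speeds accumulating at the long-wave speed, provided that the quadratic coefficient of the associated KdV equation is nonzero. The density may be continuous or layered, and a background current is allowed. The waves are spliced together from well-separated humps in the manner of Lin's method, with the resonant wave confined to the gaps between the humps. Each maximal interval of speeds on which a single hump radiates contains infinitely many speeds with an $N$-hump solitary wave, for every $N\ge2$. The proof needs no lower bound on the radiation of a single hump.
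\end{abstract}

\maketitle

\section{Introduction}

Internal solitary waves are among the most conspicuous nonlinear features of the coastal ocean, and they have been studied for decades in the field, in the laboratory and analytically \cite{HM}. The basic model is the incompressible Euler system
\begin{equation}\label{eq:euler}
\varrho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla\Pi=-g\varrho\,\mathbf e_2,\qquad
\varrho_t+\mathbf u\cdot\nabla\varrho=0,\qquad \nabla\cdot\mathbf u=0
\end{equation}
for a two-dimensional fluid over a flat bed, bounded above by a free surface or a rigid lid. A stratified fluid carries long linear waves with speeds $c_1>c_2>\cdots$, and formal expansions attach a Korteweg--de Vries (KdV) soliton to each of these speeds \cite{PS,Benjamin}. A basic question is near which of them \eqref{eq:euler} really has solitary waves.

For supercritical speeds $c>c_1$ the theory is well developed. Solitary waves of small and large amplitude exist under a lid \cite{Turner,Kirch,AT} and under a free surface \cite{CWW}. For a homogeneous fluid this is the whole picture, since there are no subcritical solitary waves without stagnation, whatever the vorticity \cite{KLW}.

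In a stratified fluid, a wave with speed slightly above $c_2$ travels together with a periodic wave of the first mode, and it is expected to radiate into that wave \cite{AG}. Accordingly, the rigorous results in this regime give \emph{generalized} solitary waves, which approach small ripples at infinity \cite{SS,Lombardi}. The difficulty affects the most commonly observed internal waves. Under a free surface, $c_1$ is the speed of surface waves and the first internal mode has speed $c_2$, so the known existence theorems for these waves depend on the rigid-lid approximation. Under a lid the same difficulty appears for mode-2 waves. Localized mode-2 waves can be obtained by reflection if the Boussinesq approximation is made and the stratification is symmetric about mid-depth \cite{DA}. Without such a symmetry, they have been computed in three-layer fluids at special parameter values, sometimes with several humps \cite{BCM,DBM}. We know of no proof that, for a general stratification, \eqref{eq:euler} has even one solitary wave with speed near $c_2$.

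In this paper we prove that it has infinitely many, whenever the quadratic KdV coefficient is nonzero. The result covers both upper boundary conditions, continuous and layered densities, and background currents without critical levels. In particular, the nonexistence theorem of \cite{KLW} does not extend to stratified fluids.

We take our approach from the construction of multi-kinks in discrete Klein--Gordon lattices by Parker, Kevrekidis and Aceves \cite{PKA}, which is based on Lin's method \cite{Lin,Sandstede}. There, well-separated kinks and antikinks are spliced together with small remainders. Their tails exert forces that would rule out a bound state in the continuum, but a second small effect, the Peierls--Nabarro barrier, holds them in place. In our problem the tails of neighboring humps repel each other, and the balancing effect is the resonant wave trapped between them. One feature is different. The primary kink of \cite{PKA} is an exact solution, while our primary hump need not be one. We therefore splice copies of its front half and of the mirror image of that half.

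The cancellation of radiation has several precursors. Mielke, Holmes and O'Reilly \cite{MHO} obtained cascades of multi-loop homoclinic orbits to a saddle-center, under a sign condition, by unfolding a given homoclinic loop; see also \cite{CMYK}. Calvo and Akylas \cite{CA} showed by formal asymptotics that radiating solitary waves of model equations can form localized bound states. Rigorous constructions in singular limits \cite{BGG,BGP} rest on an asymptotic formula for an exponentially small splitting. Near the resonance that is relevant here, J\'ez\'equel, Bernard and Lombardi \cite{JBL} found multi-loop orbits homoclinic to small periodic orbits, and left open the existence of orbits homoclinic to the equilibrium. We assume neither a primary loop nor a formula for the splitting. All our errors are estimated \emph{relative} to the splitting, so its size does not matter.

Section~\ref{sec:bg} formulates the problem and the hypotheses, and introduces the four-dimensional system that governs small waves. Section~\ref{sec:main} states the results, and Section~\ref{sec:ex} checks the hypotheses for two classical stratifications. After some concluding comments, Theorems~\ref{th:ode} and~\ref{th:euler} are proved in the appendices.

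\section{Mathematical background}\label{sec:bg}

We scale the undisturbed depth to $1$. Far from the wave, the fluid has density $\rho(y)$ and horizontal velocity $u_0(y)$, where $0\le y\le1$. Both functions are piecewise smooth with finitely many jumps, and $\rho$ is positive and nonincreasing. We look for waves of speed $c>\sup u_0$ in the classical semi-Lagrangian variables \cite{Turner}. In the frame of the wave, the streamline that has height $y$ at infinity is the graph of $x\mapsto y+\eta(x,y)$. Put
\begin{equation}\label{eq:defs}
m=\rho\,(c-u_0)^2,\qquad w=\frac{\eta_x}{1+\eta_y},\qquad
\sigma=\frac m2\left(1-\frac{1+\eta_x^2}{(1+\eta_y)^2}\right).
\end{equation}
On this streamline the density is $\rho(y)$, the velocity is $(u_0-c)\big((1+\eta_y)^{-1},w\big)$, and the pressure is $\Pi_0(y)+\sigma-g\rho\eta$, where $\Pi_0'=-g\rho$. Incompressibility, transport of density and Bernoulli's law then hold identically. What remains of \eqref{eq:euler} is the vertical momentum balance
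\begin{equation}\label{eq:strong}
m\,w_x+(\sigma-g\rho\eta)_y+g\rho\,\eta_y=0 .
\end{equation}
The pressure must be continuous across interfaces, and $\eta=0$ at $y=0$. At $y=1$ we require $\sigma=g\rho\eta$ for a free surface and $\eta=0$ for a lid.

Let $V=\{\chi\in H^1(0,1):\chi(0)=0\}$ for a free surface and $V=H^1_0(0,1)$ for a lid, and let $W=V\cap W^{1,\infty}(0,1)$. Equation \eqref{eq:strong}, together with the interface and boundary conditions, reads
\begin{equation}\label{eq:weak}
\int_0^1 m\,w_x\chi\,dy=\int_0^1\sigma\chi_y\,dy-g\,b(\eta,\chi)\quad(\chi\in V),
\qquad b(\eta,\chi)=\int_0^1\rho\,(\eta\chi)_y\,dy .
\end{equation}
By a \emph{solitary wave} we mean a nonzero solution $\eta\in C^2(\R;W)$ of \eqref{eq:weak}, with $\inf(1+\eta_y)>0$, such that $\|\eta(x)\|_W+\|\eta_x(x)\|_W$ decays exponentially as $|x|\to\infty$.

Since $|b(\eta,\eta)|\le C\|\eta\|_{L^2}\|\eta_y\|_{L^2}$, the form
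\[
a_c(\eta,\chi)=\int_0^1m\,\eta_y\chi_y\,dy-g\,b(\eta,\chi)
\]
on $V$ is closed and bounded below. It defines a self-adjoint operator $A_c$ on $L^2(m\,dy)$ with compact resolvent, and the linearization of \eqref{eq:weak} is $\eta_{xx}=A_c\eta$. Long waves correspond to the kernel of $A_c$, and periodic waves to its negative eigenvalues.

\begin{hypothesis}\label{hyp:mode}
There is a speed $c_2>\sup u_0$ at which $A_{c_2}$ has a one-dimensional kernel and exactly one negative eigenvalue $-\omega^2$, counted with multiplicity.
\end{hypothesis}

\begin{remark}\label{rem:auto}
Suppose that $u_0=0$. The squares of the long-wave speeds are the positive eigenvalues of the nonnegative form $g\,b(\eta,\eta)=g\rho(1)\eta(1)^2-g\int\eta^2d\rho$ relative to $\int\rho\eta_y^2\,dy$. They are simple by Sturm--Liouville theory, and their number is the rank of $b$. By the min-max principle, Hypothesis~\ref{hyp:mode} holds for every nonconstant $\rho$ under a free surface, and for every $\rho$ with more than two values under a lid.
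\end{remark}

Let $m_*=\rho(c_2-u_0)^2$. Let $\phi$ and $\psi$ be real eigenfunctions of $A_{c_2}$ for the eigenvalues $0$ and $-\omega^2$, normalized in $L^2(m_*dy)$. The coefficients of the KdV approximation are
\begin{equation}\label{eq:coeff}
\beta=2\int_0^1\rho\,(c_2-u_0)\,\phi_y^2\,dy>0,\qquad \gamma=\int_0^1m_*\,\phi_y^3\,dy .
\end{equation}
The next assumption is the usual condition for the KdV equation to have a soliton.

\begin{hypothesis}\label{hyp:kdv}
$\gamma\neq0$.
\end{hypothesis}

We treat $x$ as an evolution variable. Let $\varepsilon^2=\beta(c-c_2)$ and $t=\varepsilon x$. In Appendix~\ref{app:B} we reduce \eqref{eq:weak} to a system for $U=(Q,P,Z)\in\R\times\R\times\C$ of the form
\begin{equation}\label{eq:ode}
Q'=P+\varepsilon G_1,\qquad P'=Q-\tfrac32Q^2+\varepsilon G_2,\qquad
Z'=\frac{i\omega}{\varepsilon}Z+\varepsilon G_3,
\end{equation}
with the first integral
\begin{equation}\label{eq:H}
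H=\tfrac12\left(P^2-Q^2+Q^3+|Z|^2\right)+\varepsilon G_4 .
\end{equation}
Here $Q$ is the amplitude of the long wave and $Z$ is the amplitude of the resonant wave. The construction uses only the following properties, which we verify for the Euler equations in Appendix~\ref{app:B}.

\begin{hypothesis}\label{hyp:ode}
We have $\omega>0$. For $|U|\le3$ and small $\varepsilon>0$, the functions $G_j(U,\varepsilon)$ and their $U$-derivatives up to order three are bounded and jointly continuous. Moreover $G_j(0,\varepsilon)=0$ and $D_UG_4(0,\varepsilon)=0$. The function $H$ is conserved by \eqref{eq:ode} and invariant under $R(Q,P,Z)=(Q,-P,\bar Z)$, and $RU(-t)$ solves \eqref{eq:ode} whenever $U(t)$ does.
\end{hypothesis}

If the $G_j$ are dropped, \eqref{eq:ode} has the homoclinic orbit
\[
U_0=(Q_0,Q_0',0),\qquad Q_0(t)=\sech^2(t/2).
\]
The origin is a saddle-center with one-dimensional stable and unstable manifolds, so this orbit need not persist.

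\section{Multi-hump solitary waves}\label{sec:main}

Let $\Gamma$ be the branch of the unstable manifold that follows $U_0$ up to its maximum. There $\Gamma$ misses its mirror image by an amount $\delta(\varepsilon)$ in the $Z$ direction. We join $N$ humps, each close to $\Gamma$ on the way up and to its mirror image on the way down. Let $2\tau_j$ be the length of the $j$th gap and let $Y_j$ be the value of $Z$ in its middle. To leading order, the pieces fit together if
\begin{equation}\label{eq:formal}
Y_je^{-i\Omega\tau_j}-Y_{j-1}e^{i\Omega\tau_{j-1}}=\delta\quad(1\le j\le N),\qquad Y_0=Y_N=0,
\end{equation}
where $\Omega\approx\omega/\varepsilon$. In addition, conservation of $H$ makes $|Y_j|$ comparable to the size of the tails in the middle of the gap. As in \cite{PKA}, only nearest neighbors interact. The exact version of \eqref{eq:formal} is derived and solved in Appendix~\ref{app:A}.

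Given a constant $C$, we call a solution $U$ of \eqref{eq:ode} an \emph{$N$-pulse} if $U(-t)=RU(t)$, if $U$ decays exponentially as $|t|\to\infty$, and if for some $t_1<\dots<t_N$
\begin{equation}\label{eq:pulse}
\sup_t\Big|U(t)-\sum_{j=1}^NU_0(t-t_j)\Big|\le C\varepsilon,\qquad t_{j+1}-t_j\ge\log(1/\varepsilon).
\end{equation}

\begin{theorem}\label{th:ode}
Assume Hypothesis~\ref{hyp:ode}. There are constants $\varepsilon_0,C>0$ and a relatively closed set $E\subset(0,\varepsilon_0)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\varepsilon\in E$, system \eqref{eq:ode} has a $1$-pulse.
\item[(ii)] Let $J$ be a connected component of $(0,\varepsilon_0)\setminus E$ and let $N\ge2$. Then \eqref{eq:ode} has an $N$-pulse for a sequence of values $\varepsilon\in J$ that decreases to $\inf J$.
\end{enumerate}
\end{theorem}

For the Euler equations, we call a solitary wave an \emph{$N$-hump wave} if it is even in $x$ and if, for some $x_1<\dots<x_N$ with $x_{j+1}-x_j\ge\varepsilon^{-1}\log(1/\varepsilon)$,
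\begin{equation}\label{eq:hump}
\sup_x\Big\|\eta(x,\cdot)-\frac{\varepsilon^2}{\gamma}\,\phi\sum_{j=1}^N\sech^2\frac{\varepsilon(x-x_j)}2\Big\|_{W}\le C\varepsilon^3,
\qquad \varepsilon=\sqrt{\beta(c-c_2)} .
\end{equation}
The following theorem is our main result.

\begin{theorem}\label{th:euler}
Assume Hypotheses~\ref{hyp:mode} and~\ref{hyp:kdv}, with either a free surface or a rigid lid. There are constants $c^*>c_2$ and $C>0$ and a relatively closed set $\mathcal E\subset(c_2,c^*)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $c\in\mathcal E$ there is a $1$-hump wave of speed $c$.
\item[(ii)] Let $J$ be a connected component of $(c_2,c^*)\setminus\mathcal E$ and let $N\ge2$. Then there are $N$-hump waves for a sequence of speeds in $J$ that decreases to $\inf J$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Under Hypotheses~\ref{hyp:mode} and~\ref{hyp:kdv}, the Euler equations have solitary waves of arbitrarily small amplitude, with speeds decreasing to $c_2$. More precisely, either there are $1$-hump waves at all speeds in some interval $(c_2,c')$, or for every $N\ge2$ the speeds of $N$-hump waves accumulate at $c_2$.
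\end{corollary}

\begin{proof}
If $\mathcal E$ contains an interval $(c_2,c')$, use (i). Otherwise there are speeds $c\notin\mathcal E$ arbitrarily close to $c_2$. Applying (ii) to the component containing $c$ gives an $N$-hump wave with speed in $(c_2,c)$.
\end{proof}

\begin{remark}
We do not determine the set $\mathcal E$. The asymptotics of \cite{AG} suggest that it is typically empty when $c^*$ is close to $c_2$, so that the second alternative holds. The existence of solitary waves does not depend on this.
\end{remark}

\begin{remark}
The sign of $|Z|^2$ in \eqref{eq:H} is essential. It allows an orbit with $H=0$ to turn around at $Q\approx|Z|$ and start a new hump. This is the definite case of the $0^2i\omega$ resonance considered in \cite{JBL}. In the presence of the symmetry $R$, Theorem~\ref{th:ode} provides the orbits homoclinic to the equilibrium whose existence was left open there.
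\end{remark}

\section{Examples}\label{sec:ex}

In both examples $u_0=0$, so Hypothesis~\ref{hyp:mode} holds by Remark~\ref{rem:auto}. It remains to compute $\gamma$, and for this the normalization of $\phi$ is irrelevant.

First consider two homogeneous layers under a free surface. The lower layer has depth $h_1$ and density $1$, and the upper layer has depth $h_2=1-h_1$ and density $d\in(0,1)$. The function $\phi$ is piecewise linear, with slopes $k_1$ and $k_2$. With $\Lambda=c^2/g$, the surface and interface conditions are
\[
\Lambda k_2=h_1k_1+h_2k_2,\qquad \Lambda(k_1-dk_2)=(1-d)h_1k_1 .
\]
Hence $(h_1-\Lambda)(h_2-\Lambda)=d\,h_1h_2$. The speed $c_2$ corresponds to the smaller root, which lies in $(0,\min\{h_1,h_2\})$. We may take $k_1=h_2-\Lambda$ and $k_2=-h_1$, and then
\[
\int_0^1\rho\,\phi_y^3\,dy=h_1(h_2-\Lambda)\left[(h_2-\Lambda)^2-h_1(h_1-\Lambda)\right].
\]
If $h_2\le h_1$, the bracket is negative. Thus, whenever the upper layer is no deeper than the lower one, Corollary~\ref{cor:main} gives internal solitary waves beneath a free surface for \emph{every} density ratio. By \eqref{eq:hump}, each hump depresses the interface and raises the surface. If $h_2>h_1$, the bracket is a quadratic polynomial in $\Lambda$, so at most two density ratios are excluded.

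Next consider the exponential stratification $\rho=e^{-2\mu y}$, $\mu>0$, under a lid. With $k=2\pi$ we have $\phi=e^{\mu y}\sin ky$ and $c_2^2=2\mu g/(\mu^2+k^2)$. Direct integration gives
\[
\int_0^1\rho\,\phi_y^3\,dy=-\frac{2\mu k^3(e^\mu-1)}{\mu^2+9k^2}\neq0 .
\]
Hence mode-2 solitary waves exist for every $\mu>0$.

\section{Conclusions and future challenges}

We have shown that resonance with the first mode does not prevent the stratified Euler equations from having solitary waves of the second mode. If a single hump radiates, several humps can be spliced together so that the radiation stays between them. The speed is the only parameter that has to be adjusted.

Several questions remain. To decide between the alternatives in Corollary~\ref{cor:main}, one would need to show that $\delta(\varepsilon)$ does not vanish identically, presumably by computing a Stokes constant. Near $c_n$ with $n\ge3$ there are $n-1$ resonant waves, and we expect that parameters other than the speed must be tuned. For gravity-capillary waves with weak surface tension, the sign of $|Z|^2$ in \eqref{eq:H} is reversed \cite{JBL}, and our construction does not apply. Finally, we have not considered stability. A reduction of the spectral problem to a matrix equation, as in \cite{PKA,Sandstede}, would be a natural first step.

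\appendix

\section{Proof of Theorem~\ref{th:ode}}\label{app:A}

All constants and $O(\cdot)$ estimates are uniform in $\varepsilon$ and in the number of humps. We decrease $\varepsilon_0$ finitely many times.

\subsection{Coordinates}
The Jacobian of \eqref{eq:ode} at $0$ is an $O(\varepsilon)$ perturbation of a normal matrix with eigenvalues $\pm1$ and $\pm i\omega/\varepsilon$. Its eigenvalues and spectral projections $\pi_k$ are therefore continuous in $\varepsilon$ and within $O(\varepsilon)$ of the unperturbed ones. Its spectrum is invariant under conjugation and, by reversibility, under negation. So the eigenvalues are $\pm\kappa$ and $\pm i\Omega$, with real
\[
\kappa=1+O(\varepsilon),\qquad\Omega=\omega/\varepsilon+O(\varepsilon).
\]
Let $\pi_k^0$ be the unperturbed projections. The matrix $\sum_k\pi_k\pi_k^0=I+O(\varepsilon)$ is real and commutes with $R$. Using it as a change of coordinates turns the linear part into $(\kappa P,\kappa Q,i\Omega Z)$.

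The quadratic part of $H$ is conserved by this linear flow, so it is a combination of $P^2-Q^2$ and $|Z|^2$, with coefficients $\frac12+O(\varepsilon)$. We rescale $Z$ and $H$ by real factors $1+O(\varepsilon)$ to make both coefficients $\frac12$. These changes do not affect \eqref{eq:pulse}, apart from the value of $C$. With new functions $G_j$, the system on $|U|\le2$ is now
\begin{equation}\label{eq:ode2}
Q'=\kappa P+\varepsilon G_1,\qquad P'=\kappa Q-\tfrac32Q^2+\varepsilon G_2,\qquad Z'=i\Omega Z+\varepsilon G_3 .
\end{equation}
The integral $H$ still has the form \eqref{eq:H}, all $G_j$ vanish at $0$, and
\[
|DG_j|\le C|U|\quad(j=1,2,3),\qquad |DG_4|\le C|U|^2 .
\]
In terms of $\xi_\pm=(Q\pm P)/2$ we have
\begin{equation}\label{eq:xi}
\xi_\pm'=\pm\kappa\xi_\pm+n_\pm(U),\qquad 2H=|Z|^2-4\xi_+\xi_-+O(|U|^3),
\end{equation}
where $n_\pm(0)=0$ and $|Dn_\pm|\le C|U|$. The term $i\Omega Z$ is skew-symmetric, so Gronwall estimates on bounded time intervals are uniform in $\varepsilon$.

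We use two parts of the set $\{H=0,\ P=0\}$. At $(1,0,0)$ we have $H=O(\varepsilon)$ and $\partial_QH=\frac12+O(\varepsilon)$. Near this point the set is therefore a graph over a disc in the $Z$-plane whose radius does not depend on $\varepsilon$. We call the point with $Z=z$ the \emph{crest} $z$.

For small $Y\neq0$, the function $Q\mapsto H(Q,0,Y)$ is strictly decreasing on $[|Y|/2,2|Y|]$ and changes sign there. Its zero satisfies $Q=|Y|+O(|Y|^2)$, and we call the resulting point the \emph{trough} $Y$. Crests and troughs depend continuously on their coordinate and on $\varepsilon$, and $R$ acts on them by complex conjugation of the coordinate.

\subsection{The primary orbit}

\begin{lemma}\label{lem:primary}
There is a solution $\Gamma=(Q_\Gamma,P_\Gamma,Z_\Gamma)$ of \eqref{eq:ode2} on $(-\infty,1]$, depending continuously on $\varepsilon$, such that $P_\Gamma(0)=0$ and
\begin{gather*}
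|\Gamma(t)-U_0(t)|\le C\varepsilon,\qquad |\Gamma(t)|+|\Gamma'(t)|\le Ce^{\kappa t},\qquad |Z_\Gamma(t)|\le C\varepsilon e^{2\kappa t},\\
\xi_+(\Gamma(t))=Be^{\kappa t}+O(e^{2\kappa t}),\qquad C^{-1}\le B=B(\varepsilon)\le C .
\end{gather*}
\end{lemma}

\begin{proof}
For a small fixed $\alpha_0>0$, consider on $t\le0$ the equations
\begin{gather*}
\xi_+(t)=\alpha_0e^{\kappa t}-\int_t^0e^{\kappa(t-s)}n_+\,ds,\qquad
\xi_-(t)=\int_{-\infty}^te^{-\kappa(t-s)}n_-\,ds,\\
Z(t)=\varepsilon\int_{-\infty}^te^{i\Omega(t-s)}G_3\,ds .
\end{gather*}
For $\mu=3/4$ and for $\mu=\kappa$, the right side is a contraction on a ball of radius $O(\alpha_0)$ in the norm $\sup e^{-\mu t}|U(t)|$. This is uniform in $\varepsilon$, because $|e^{i\Omega t}|=1$ and $2\mu>\kappa$.

For $\mu=3/4$ the map is continuous in $\varepsilon$. It differs by $O(\varepsilon)$ from the map obtained by setting $\kappa=1$ and dropping the $G_j$, whose fixed point is a translate of $U_0$. For $\mu=\kappa$ we obtain the decay of $U$. The integral equations then give the bound on $Z$ and the expansion of $\xi_+$, with coefficient $\alpha_0+O(\alpha_0^2)$. The bound on the derivative follows because $\Omega|Z|\le Ce^{2\kappa t}$.

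We continue the solution over a bounded time interval by Gronwall's inequality. Since $Q_0''(0)=-\frac12$, the component $P$ has a simple zero within $O(\varepsilon)$ of the maximum of the translate of $Q_0$. We shift this zero to $t=0$.
\end{proof}

Since $H(\Gamma)=0$, the point $\Gamma(0)$ is a crest $z_0=O(\varepsilon)$. Define
\[
\delta(\varepsilon)=z_0-\bar z_0\in i\R,\qquad E=\{\varepsilon\in(0,\varepsilon_0):\delta(\varepsilon)=0\}.
\]
The function $\delta$ is continuous and $|\delta|\le C\varepsilon$. If $\varepsilon\in E$, then $R$ fixes $\Gamma(0)$, and reflection extends $\Gamma$ to a $1$-pulse. This proves (i).

\subsection{The pieces}

\begin{lemma}\label{lem:up}
There is $r_0>0$ such that the following holds for small $\varepsilon$ and $0<|Y|\le r_0$. The solution $U$ starting at the trough $Y$ has $P>0$ on an interval $(0,\tau)$, and at time $\tau=\tau(Y)$ it is at a crest $F(Y)$. Both $\tau$ and $F$ are continuous in $(Y,\varepsilon)$, and
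\begin{align}
|U(t)-\Gamma(t-\tau)|&\le C|Y|\qquad(0\le t\le\tau),\label{eq:close}\\
F(Y)&=z_0+Ye^{i\Omega\tau}\,(1+O(\varepsilon)),\label{eq:F}\\
\kappa\tau&=\log\frac{2B}{|Y|}+O\Big(|Y|\log\frac1{|Y|}\Big).\label{eq:tau}
\end{align}
\end{lemma}

\begin{proof}
Let $\alpha>0$ be small. In Steps 1 and 2 the constants do not depend on $\alpha$. Afterwards $\alpha$ is fixed, and $r_0$ and $\varepsilon_0$ are taken small in terms of it.

\emph{Step 1: leaving the origin.} Initially $\xi_+=\xi_-=|Y|/2+O(|Y|^2)$ and $Z=Y$. So $U$ starts in the region
\[
|\xi_-|\le\xi_+\le\alpha,\qquad |Z|\le3\xi_+ .
\]
In this region, \eqref{eq:xi} and $H=0$ give
\[
(\log\xi_+)'=\kappa+O(\xi_+),\qquad
\Big(\frac{\xi_-}{\xi_+}\Big)'=-2\kappa\frac{\xi_-}{\xi_+}+O(\xi_+),\qquad
|Z|^2\le4\xi_+^2+O(\xi_+^3).
\]
Hence $U$ can leave the region only through $\xi_+=\alpha$. It does so at a finite time $T$, and $P=\xi_+-\xi_->0$ on $(0,T]$. Since $\xi_+'\ge\xi_+/2$, we have $\int_0^T\xi_+\,dt\le2\alpha$. It follows that $\xi_+(t)=\alpha e^{\kappa(t-T)+O(\alpha)}$, and so
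\begin{equation}\label{eq:crude}
|U(t)|\le C\alpha e^{\kappa(t-T)}\quad(0\le t\le T),\qquad C^{-1}|Y|\le\alpha e^{-\kappa T}\le C|Y| .
\end{equation}

\emph{Step 2: the remainder.} By Lemma~\ref{lem:primary} there is $t_\alpha<-1$ with $\xi_+(\Gamma(t_\alpha))=\alpha$ and $\alpha/2\le Be^{\kappa t_\alpha}\le2\alpha$. Let
\[
X(t)=U(t)-\Gamma(t_\alpha+t-T).
\]
On $[0,T]$ this function solves the linear part of \eqref{eq:ode2} with an added term $M(t)X$, where $|M(t)|\le C\alpha e^{\kappa(t-T)}$. Also $\xi_+(X(T))=0$, and $|X(0)|\le C|Y|$ by \eqref{eq:crude}.

As in Lin's method, we integrate the $\xi_+$ component backward from $T$, and the $\xi_-$ and $Z$ components forward from $0$. All three kernels have modulus at most $1$. Therefore
\[
\sup_{[0,T]}|X|\le C|Y|+C\alpha\sup_{[0,T]}|X| .
\]
We fix $\alpha$ so small that this gives $\sup_{[0,T]}|X|\le C|Y|$.

\emph{Step 3: reaching the crest.} By Gronwall's inequality, the bound $|X|\le C|Y|$ extends to $t\le T-t_\alpha+1$. The function $Q_0'$ is bounded below by a positive constant on $[t_\alpha,-\frac12]$, and $Q_0-\frac32Q_0^2<-\frac13$ on $[-\frac12,\frac12]$. So along $U$ the component $P$ stays positive until $t=T-t_\alpha-\frac12$, and it satisfies $P'<-\frac14$ during the next unit of time. Since $P_\Gamma(0)=0$, its first positive zero is simple and occurs at
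\[
\tau=T-t_\alpha+O(|Y|).
\]
The point $U(\tau)$ is a crest, and continuity of $\tau$ and $F$ follows from the simplicity of the zero. As $\Gamma'$ is bounded, replacing the shift $T-t_\alpha$ by $\tau$ changes $X$ by $O(|Y|)$. This proves \eqref{eq:close}.

\emph{Step 4: the resonant component.} On $[0,\tau]$ we have $|U(t)|+|\Gamma(t-\tau)|\le Ce^{\kappa(t-\tau)}$. By \eqref{eq:close} and the bound on $DG_3$, the difference $\tilde Z(t)=Z(t)-Z_\Gamma(t-\tau)$ satisfies
\[
|\tilde Z'-i\Omega\tilde Z|\le C\varepsilon e^{\kappa(t-\tau)}|Y| .
\]
Thus $F(Y)-z_0=\tilde Z(\tau)=e^{i\Omega\tau}\tilde Z(0)+O(\varepsilon|Y|)$. By Lemma~\ref{lem:primary} and \eqref{eq:crude}, $\tilde Z(0)=Y+O(\varepsilon|Y|^2)$. This proves \eqref{eq:F}.

\emph{Step 5: the time.} The backward integral from Step 2 gives
\[
|\xi_+(X(0))|\le C\int_0^Te^{-\kappa t}e^{\kappa(t-T)}|Y|\,dt\le C|Y|^2\log(1/|Y|).
\]
On the other hand, $\xi_+(X(0))=|Y|/2-Be^{\kappa(t_\alpha-T)}+O(|Y|^2)$. Together with the formula for $\tau$ in Step 3, this proves \eqref{eq:tau}.
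\end{proof}

The descending pieces are obtained by reflection.

\begin{lemma}\label{lem:down}
Let $0<|z-\bar z_0|<r_0/2$. There is a unique $Y$ with $0<|Y|<r_0$ and $F(\bar Y)=\bar z$, and it is continuous in $(z,\varepsilon)$. The solution starting at the crest $z$ reaches the trough $Y$ at time $\tau(\bar Y)$. Until then it stays within $C|Y|$ of $R\Gamma(-t)$, and
\begin{equation}\label{eq:down}
Y=(z-\bar z_0)\,e^{i\Omega\tau(\bar Y)}\,(1+O(\varepsilon)).
\end{equation}
\end{lemma}

\begin{proof}
Set $F(0)=z_0$. By \eqref{eq:F}, $F$ is continuous on $|Y|\le r_0$ and $|F(Y)-z_0|\ge|Y|/2$. It is injective, because for $Y\ne0$ the trough $Y$ is the first point with $P=0$ on the backward orbit of the crest $F(Y)$.

By invariance of domain, the image of the open disc $|Y|<r_0$ is open. Its intersection with the disc $|z-z_0|<r_0/2$ is nonempty, and it is relatively closed because the image of the circle $|Y|=r_0$ avoids that disc. So the image contains the whole disc. Continuity of the inverse in $(z,\varepsilon)$ follows from injectivity and compactness.

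If $U$ is the solution from the trough $\bar Y$ to the crest $\bar z$, then $RU(\tau(\bar Y)-t)$ runs from the crest $z$ to the trough $Y$. The remaining claims follow from \eqref{eq:close} and the complex conjugate of \eqref{eq:F}.
\end{proof}

\subsection{The matching conditions}
Fix a component $J$ of $(0,\varepsilon_0)\setminus E$. On $J$ the argument of $\delta$ is constant. We follow $\Gamma$ forward through successive crests $z_1=z_0,z_2,\dots$ and troughs $Y_1,Y_2,\dots$, and we put
\[
S_j=\frac{z_j-\bar z_0}{\delta},\qquad\text{so that } S_1=1 .
\]
Suppose that $0.9\le|S_j|\le1.1$. Since $|\delta|\le C\varepsilon$, Lemmas~\ref{lem:up} and~\ref{lem:down} define $Y_j$ and $z_{j+1}=F(Y_j)$, continuously in $\varepsilon$. With $\tau_j^-=\tau(\bar Y_j)$ and $\tau_j^+=\tau(Y_j)$, they give
\begin{align}
Y_j&=\delta S_je^{i\Omega\tau_j^-}(1+O(\varepsilon)),\label{eq:Y}\\
S_{j+1}-1&=S_je^{i\Omega(\tau_j^-+\tau_j^+)}(1+O(\varepsilon)),\label{eq:S}\\
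\kappa\tau_j^\pm&=\log(2B/|\delta|)-\log|S_j|+O(\varepsilon\log(1/\varepsilon)).\label{eq:times}
\end{align}
The factors $1+O(\varepsilon)$ are continuous functions of $\varepsilon$. These relations are the exact form of \eqref{eq:formal}.

An orbit that meets the fixed set of $R$ is symmetric about that point. If it comes from the origin, it therefore returns to the origin. Since $\delta$ is imaginary, $z_{j+1}$ is real exactly when $\re S_{j+1}=\frac12$. Consequently, provided that $0.9\le|S_i|\le1.1$ for all $i\le j$,
\begin{equation}\label{eq:crit}
\begin{aligned}
Y_j\in\R\quad&\text{gives a $2j$-pulse},\\
\re S_{j+1}=\tfrac12\quad&\text{gives a $(2j+1)$-pulse}.
\end{aligned}
\end{equation}
To check \eqref{eq:pulse}, let $t_i$ be the times of the crests. Every $|Y_i|$ is $O(\varepsilon)$, so by Lemmas~\ref{lem:primary}--\ref{lem:down} the orbit is within $C\varepsilon$ of $U_0(t-t_i)$ on the two pieces adjacent to $t_i$. By \eqref{eq:times}, each interior piece has length at least $\kappa^{-1}\log(1/(C\varepsilon))$. This gives the lower bound on the spacing. It also shows that the tails of all the other translates of $U_0$ add up to $O(\varepsilon)$, since $\kappa=1+O(\varepsilon)$. The two end pieces are $\Gamma$ and its mirror image, and they decay exponentially.

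It remains to satisfy \eqref{eq:crit}. Let $\varepsilon$ decrease to $\inf J$. If $\inf J=0$, then $\delta\to0$ because $|\delta|\le C\varepsilon$. If $\inf J>0$, then $\inf J\in E$, and again $\delta\to0$. In both cases \eqref{eq:times} shows that
\[
\Omega\tau_1^-\to\infty,\qquad \Theta:=\Omega(\tau_1^-+\tau_1^+)\to\infty .
\]
By \eqref{eq:Y} and the intermediate value theorem, $Y_1$ is real for a sequence of values of $\varepsilon$ decreasing to $\inf J$. This proves (ii) for $N=2$.

For $N\ge3$, choose a compact interval $I_1\subset J$ on which $\max\Theta-\min\Theta=4\pi$. There are such intervals arbitrarily close to $\inf J$, so it suffices to find an $N$-pulse in $I_1$. We construct compact intervals $I_1\supset I_2\supset\cdots$ with the following property.
\begin{enumerate}
\item[$(*_j)$] On $I_j$ we have $0.9\le|S_i|\le1.1$ for all $i\le j$, and a continuous argument of $S_{j+1}-1$ varies by at least $2\pi$.
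\end{enumerate}
Property $(*_1)$ follows from \eqref{eq:S}.

Assume $(*_j)$. By \eqref{eq:S}, $0.8\le|S_{j+1}-1|\le1.2$ on $I_j$. The number $S_{j+1}-1$ is positive at one point of $I_j$ and negative at another. At these points $S_{j+1}\ge1.8$ and $|S_{j+1}|\le0.2$, respectively. In between, $\re S_{j+1}$ takes the value $\frac12$, which gives a $(2j+1)$-pulse.

Also, between these two points there is a compact interval $I_{j+1}$ on which $0.9\le|S_{j+1}|\le1.1$, with $|S_{j+1}|=0.9$ at one endpoint and $|S_{j+1}|=1.1$ at the other. On $I_{j+1}$,
\[
2\re S_{j+1}=1+|S_{j+1}|^2-|S_{j+1}-1|^2\ge1+0.81-1.44>0,
\]
so the argument of $S_{j+1}$ varies by less than $\pi$. Comparing \eqref{eq:times} for the indices $j+1$ and $1$ gives
\[
\Omega\tau_{j+1}^\pm-\frac\Theta2=-\frac\Omega\kappa\Big(\log|S_{j+1}|+O(\varepsilon\log(1/\varepsilon))\Big).
\]
If $\varepsilon_0$ is small, independently of $j$, the right side exceeds $10\pi$ at one endpoint of $I_{j+1}$ and is less than $-10\pi$ at the other. Meanwhile $\Theta/2$ varies by at most $2\pi$. So $\Omega\tau_{j+1}^-$ and $\Omega\tau_{j+1}^+$ both change by at least $18\pi$ between the endpoints, in the same direction.

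By \eqref{eq:Y}, the argument of $Y_{j+1}$ then changes by more than $\pi$. Hence $Y_{j+1}$ is real somewhere in $I_{j+1}$, which gives a $(2j+2)$-pulse. By \eqref{eq:S}, the argument of $S_{j+2}-1$ changes by more than $2\pi$, which is $(*_{j+1})$. This completes the induction and the proof of Theorem~\ref{th:ode}. \qed

\section{Proof of Theorem~\ref{th:euler}}\label{app:B}

We write $a=a_{c_2}$, $A=A_{c_2}$, $\langle f,h\rangle=\int_0^1m_*fh\,dy$ and $\nu=c-c_2$. Spatial dynamics for stratified flows goes back to Kirchg\"assner \cite{Kirch}. The free surface and the interfaces produce nonlinear boundary conditions, and we remove them by a change of variables, as is done in \cite{GW,CWW}. The version below treats all of them at once.

\subsection{The evolution equation}
Choose $K$ so that $a+K\langle\cdot,\cdot\rangle$ is coercive on $V$. For $f\in L^2$, define $\mathcal Tf\in V$ by
\[
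a(\mathcal Tf,\chi)+K\langle\mathcal Tf,\chi\rangle=\int_0^1f\chi_y\,dy\qquad(\chi\in V).
\]
Then $\mathcal T:L^2\to V$ is bounded.

Suppose that $u\in V$ satisfies $\int m_*u_y\chi_y=\int f_1\chi_y+\int f_0\chi$ for all $\chi\in V$, where $f_1\in L^\infty$ and $f_0\in L^2$. Then $m_*u_y-f_1-\int_y^1f_0$ is constant, so
\[
\|u_y\|_{L^\infty}\le C\left(\|f_1\|_{L^\infty}+\|f_0\|_{L^2}+\|u_y\|_{L^2}\right).
\]
The term $b(u,\chi)=\int\rho u\chi_y+\int\rho u_y\chi$ has the form of this right-hand side. It follows that $\mathcal T:L^\infty\to W$ is bounded, and that the domain $D(A)$ embeds continuously in $W$.

Replace $\eta_x$ in \eqref{eq:defs} by an independent variable $v\in V\subset L^\infty$, and set
\begin{equation}\label{eq:zeta}
\zeta=\eta+\mathcal T(\sigma-m_*\eta_y).
\end{equation}
The right side is an analytic map of $(\eta,v,\nu)\in W\times V\times\R$ into $W$ near the origin. It is even in $v$, and it differs from $\eta$ by $O(\|\eta\|^2+\|v\|^2+|\nu|\|\eta\|)$. By the implicit function theorem, $\eta$ is an analytic function of $(\zeta,v,\nu)$, even in $v$. The definition of $\mathcal T$ gives
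\begin{equation}\label{eq:identity}
a(\zeta,\chi)+K\langle\zeta-\eta,\chi\rangle=\int_0^1\sigma\chi_y\,dy-g\,b(\eta,\chi)\qquad(\chi\in V).
\end{equation}
Hence \eqref{eq:weak} holds if $\zeta\in D(A)$ and
\[
w_x=\mathcal W:=\frac{m_*}m\big(A\zeta+K(\zeta-\eta)\big).
\]
Let $\sigma_1$ and $\sigma_2$ be the partial derivatives of $\sigma$ with respect to $\eta_y$ and $v$. Consider the system
\begin{equation}\label{eq:evol}
\zeta_x=v+\mathcal T\big((\sigma_1-m_*)v_y+\sigma_2\mathcal V\big),\qquad
v_x=\mathcal V:=(1+\eta_y)\mathcal W+\frac{v\,v_y}{1+\eta_y}.
\end{equation}
Its right side is analytic from a neighborhood of the origin in $\mathcal Z\times\R$ into $\mathcal X$, where
\[
\mathcal Z=D(A)\times V,\qquad\mathcal X=V\times L^2 .
\]
Indeed, each product has at most one factor that is not in $L^\infty$. The system is reversed by $(\zeta,v)\mapsto(\zeta,-v)$.

Every small solution of \eqref{eq:evol} that is $C^2$ with values in $\mathcal Z$ yields a solution $\eta\in C^2$ of \eqref{eq:weak} with values in $W$. To see this, differentiate \eqref{eq:zeta} and subtract the first equation in \eqref{eq:evol}. The result is
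\[
\big[I+\mathcal T(\sigma_1-m_*)\partial_y\big](\eta_x-v)=0 .
\]
The operator in brackets is close to the identity on $V$, so $\eta_x=v$. The second equation in \eqref{eq:evol} then says that $w_x=\mathcal W$.

Along such solutions, the flow force
\begin{equation}\label{eq:flowforce}
\mathcal H=\int_0^1\frac{m\,(v^2-\eta_y^2)}{2(1+\eta_y)}\,dy+\frac g2\,b(\eta,\eta)
\end{equation}
is constant. Indeed, $\mathcal H_x=\int mw_xv-\int\sigma v_y+g\,b(\eta,v)$, and this vanishes by \eqref{eq:weak} with $\chi=v$.

\subsection{The center manifold}
We use the following theorem of Mielke \cite{Mielke}; see also \cite[Chapter 2]{HI}.

\smallskip
\emph{Let $\mathcal L$ be a closed, densely defined operator on a Hilbert space $\mathcal X$, with domain $\mathcal Z$. Suppose that its spectrum on $i\R$ consists of finitely many eigenvalues of finite algebraic multiplicity, with spectral subspace $\mathcal X_c$. Suppose that the rest of the spectrum is bounded away from $i\R$, and that $\|(ik-\mathcal L)^{-1}\|_{\mathcal X\to\mathcal X}\le C/|k|$ for real $k$ with $|k|$ large. Let $\mathcal N:\mathcal Z\times\R\to\mathcal X$ be smooth near the origin, with $\mathcal N(0,\nu)=0$ and $D_u\mathcal N(0,0)=0$. Then there is a $C^5$ map $\Psi$ from a neighborhood of the origin in $\mathcal X_c\times\R$ into the complementary spectral subspace of $\mathcal Z$, with $\Psi(0,\nu)=0$ and $D_{u_c}\Psi(0,0)=0$, whose graph is locally invariant under $u_x=\mathcal Lu+\mathcal N(u,\nu)$. Small solutions $u_c$ of the projected equation lift to solutions $u_c+\Psi(u_c,\nu)$. If a linear isometric involution reverses the equation, then $\Psi$ can be chosen to commute with it.}
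\smallskip

For \eqref{eq:evol} we have $\mathcal L(\zeta,v)=(v,A\zeta)$. By Hypothesis~\ref{hyp:mode}, $A$ is positive definite on the orthogonal complement of $\phi$ and $\psi$. On the corresponding subspace of $\mathcal X$, the form $a(\zeta,\zeta)+\langle v,v\rangle$ is the square of an equivalent norm, in which $\mathcal L$ is self-adjoint and invertible. The remaining subspace is four-dimensional and carries the eigenvalues $0,0,\pm i\omega$. So the theorem applies. On the center manifold,
\[
\zeta=q\phi+r\psi+\Psi_1,\qquad v=p\phi+s\psi+\Psi_2,
\]
where $\Psi_1$ and $\Psi_2$ are orthogonal to $\phi$ and $\psi$. The reverser is $(q,p,r,s)\mapsto(q,-p,r,-s)$.

\subsection{The reduced system}
Give $q$ and $\nu$ weight $2$, and give $p$, $r$ and $s$ weight $3$. For $n\le7$, let $O_n$ denote a $C^5$ function, possibly with values in a Banach space, which vanishes when $q=p=r=s=0$ and whose cubic Taylor polynomial contains only monomials of weight at least $n$. Then $\Psi=O_4$, and
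\[
\eta=q\phi+r\psi+O_4\ \text{ in }W,\qquad v=p\phi+s\psi+O_4\ \text{ in }V,\qquad \mathcal W=O_3\ \text{ in }L^2 .
\]
Projecting the first equation in \eqref{eq:evol} gives $q_x=p+O_5$ and $r_x=s+O_5$.

For the second equation, note that
\[
\sigma-m_*\eta_y=2\nu\rho(c_2-u_0)\,q\phi_y-\tfrac32m_*q^2\phi_y^2+O_5 .
\]
Using \eqref{eq:identity} and $a(\eta,\phi)=0$, we obtain
\[
p_x=\int_0^1m\mathcal W\phi\,dy+O_5=\int_0^1(\sigma-m_*\eta_y)\phi_y\,dy+O_5=\beta\nu q-\tfrac32\gamma q^2+O_5 .
\]
The only monomials of weight $4$ that can occur are $q^2$ and $\nu q$. Therefore
\[
s_x=-\omega^2r+\alpha_1q^2+\alpha_2\nu q+O_5
\]
for some real constants $\alpha_1$ and $\alpha_2$. The variable
\[
z=\omega r-\omega^{-1}(\alpha_1q^2+\alpha_2\nu q)-is
\]
then satisfies $z_x=i\omega z+O_5$, and the reverser maps $z$ to $\bar z$.

Since $a(\eta,\eta)=-\omega^2r^2+O_7$, expanding \eqref{eq:flowforce} gives
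\begin{align*}
\mathcal H&=\tfrac12\langle v,v\rangle-\tfrac12a(\eta,\eta)-\tfrac12\beta\nu q^2+\tfrac12\gamma q^3+O_7\\
&=\tfrac12\left(p^2+|z|^2-\beta\nu q^2+\gamma q^3\right)+O_7 .
\end{align*}
For every $\nu$, the function $\mathcal H$ is invariant under the reverser and has a critical point at the origin.

By Hypothesis~\ref{hyp:kdv}, we may now set
\[
\beta\nu=\varepsilon^2,\qquad t=\varepsilon x,\qquad (q,p,z)=\gamma^{-1}(\varepsilon^2Q,\varepsilon^3P,\varepsilon^3Z),\qquad H=\gamma^2\varepsilon^{-6}\mathcal H .
\]
For small $\varepsilon$, the ball $|U|\le3$ lies in the domain of the center manifold. By Taylor's theorem, each function $\varepsilon^{-n}O_n$ is bounded on this ball together with its first three $U$-derivatives, because the quartic remainder and its scaled derivatives are $O(\varepsilon^8)$. The reduced equations thus take the form \eqref{eq:ode}--\eqref{eq:H}, and Hypothesis~\ref{hyp:ode} holds.

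Apply Theorem~\ref{th:ode}, and let $\mathcal E$ and $c^*$ be the images of $E$ and $\varepsilon_0$ under the increasing map $\varepsilon\mapsto c_2+\varepsilon^2/\beta$. Each $N$-pulse lifts to a solution of \eqref{eq:evol} that is $C^2$ with values in $\mathcal Z$, and hence to a solution $\eta$ of \eqref{eq:weak}. This solution is even in $x$. It is a $C^5$ function of $U(\varepsilon x)$ that vanishes at $U=0$, so $\eta$ and $\eta_x$ decay exponentially in $W$. Finally,
\[
\eta=q\phi+O_3=\gamma^{-1}\varepsilon^2Q(\varepsilon x)\,\phi+O(\varepsilon^3)\quad\text{in }W .
\]
In particular $\inf(1+\eta_y)>0$, and \eqref{eq:pulse} gives \eqref{eq:hump} with $x_j=t_j/\varepsilon$. This proves Theorem~\ref{th:euler}. \qed

\end{document}
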